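\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}

\newcommand\br{\mathbb{R}}
\newcommand\bc{\mathbb{C}}
\newcommand\bz{\mathbb{Z}}
\newcommand\cR{\mathcal{R}}
\newcommand\cM{\mathcal{M}}
\newcommand\n{\nabla}
\newcommand\ve{\varepsilon}
\newcommand\vt{\vartheta}
\newcommand\id{\operatorname{id}}
\newcommand\SO{\operatorname{SO}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Or{\operatorname{O}}
\newcommand\Spin{\operatorname{Spin}}
\newcommand\II{\mathrm{II}}
\newcommand\<{\langle}
\renewcommand\>{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{gromov}{Gromov's Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title[Curvature homogeneous metrics on closed manifolds]
{Curvature homogeneous metrics on closed manifolds and Gromov's finiteness conjecture}
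\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A Riemannian manifold is curvature homogeneous if its curvature tensor is algebraically the same at all points. Gromov conjectured that on a closed manifold, the metrics with a given curvature tensor form a finite-dimensional moduli space. We show that this is false in every dimension $n\ge3$. The three-sphere carries families of metrics, of arbitrarily large dimension, having the curvature tensor of the Heisenberg group. For $n\ge4$, a single curvature tensor is realized on every orientable torus bundle over the circle by metrics depending on a function of one variable. On certain simply connected manifolds there are families depending on an arbitrary function of any given number of variables, even when any finite number of derivatives of the curvature tensor is prescribed as well. Consequently, the Weyl--Schouten Theorem has no analogue for general homogeneous models, even up to finitely many parameters.
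\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

The purpose of this paper is to decide whether the algebraic type of the curvature tensor determines the metric of a closed manifold up to finitely many parameters. We show that it does not, in any dimension greater than two, and we deduce the corresponding statement for the Weyl tensor and conformal structures.

\begin{definition}\label{d:ch}
Let $\cR$ be an algebraic curvature tensor on the Euclidean space $\br^n$. A Riemannian manifold $M^n$ \emph{has curvature $\cR$} if for every $x\in M^n$ some linear isometry $T_xM^n\to\br^n$ takes its curvature tensor $R$ to $\cR$. Such manifolds are called \emph{curvature homogeneous}. We say that $M^n$ is \emph{modelled to order $k$} on a homogeneous space $M_0$ if for every $x$ some linear isometry takes $R,\n R,\dots,\n^kR$ at $x$ to the corresponding tensors of $M_0$.
\end{definition}

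These notions go back to Singer \cite{Sin}. For the most familiar tensors they are very restrictive. A manifold having the curvature of an irreducible symmetric space is locally isometric to that space (see \cite{TV}). The approach to the Osserman Conjecture proposed in \cite{GSV} rests on rigidity of the same kind: one first finds the possible algebraic curvature tensors and then recovers the metric from the second Bianchi identity. Nikolayevsky \cite{N} carried out the second step in dimension $16$. He also proved a Weyl--Schouten Theorem for rank-one symmetric spaces: for $n>4$, the algebraic type of the Weyl tensor of such a space determines the conformal structure locally.

For a general tensor one cannot expect uniqueness, and the question becomes how many metrics there are.

\begin{definition}\label{d:mod}
For a manifold $M$, denote by $\cM(M,\cR)$ the set of isometry classes of metrics on $M$ having curvature $\cR$. We call $\cM(M,\cR)$ \emph{infinite-dimensional} if for every $d$ there is a smooth $d$-parameter family of pairwise non-isometric metrics on $M$ having curvature $\cR$.
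\end{definition}

The following conjecture is discussed in \cite{TV} and \cite{BKV}.

\begin{gromov}
If $M$ is closed, then $\cM(M,\cR)$ is finite-dimensional for every $\cR$.
\end{gromov}

For $n=2$ this is classical. If $\cR$ is Einstein, and in particular if it is Osserman, the moduli space is locally finite-dimensional by ellipticity \cite[Chapter~12]{Bes}. On open manifolds there are complete curvature homogeneous metrics which are not locally homogeneous \cite{Sek,Tak}, and they may depend on arbitrary functions \cite{KTV1,KTV2}. Closed examples which are not locally homogeneous are much harder to find. The standard ones are the isoparametric hypersurfaces of Ferus, Karcher and M\"unzner \cite{FKM}, which come in finite-dimensional families. In low dimensions there are rigidity theorems, under inequalities on the principal Ricci curvatures when $n=3$ \cite{Yam} and for cohomogeneity one metrics when $n=4$ \cite{VZ}. To our knowledge, the conjecture has remained open in every dimension $n\ge3$.

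Our first result is the following. Let $\cR_H$ be the curvature tensor of the three-dimensional Heisenberg group, scaled to have principal Ricci curvatures $-2,-2,2$.

\begin{theorem}\label{t:s3}
The space $\cM(S^3,\cR_H)$ is infinite-dimensional.
\end{theorem}

\begin{corollary}\label{c:all}
Gromov's Conjecture is false in every dimension $n\ge3$. For $n\ne4$ it is false for simply connected manifolds.
\end{corollary}

In the families of Theorem~\ref{t:s3} the volume grows with the number of parameters. One might therefore hope that the conjecture holds near any given metric, or when derivatives of the curvature are also prescribed. The next two theorems rule this out. For $A\in\SL(n-1,\bz)$, let $M_A$ be the $T^{n-1}$-bundle over the circle with monodromy $A$. In particular, $M_{\id}=T^n$.

\begin{theorem}\label{t:torus}
For every $n\ge4$ there is a homogeneous space $M_0^n$ with the following property. Every manifold $M_A$, $A\in\SL(n-1,\bz)$, carries a metric through which, for every $d$, there passes a smooth $d$-parameter family of pairwise non-isometric real analytic metrics, all of the same volume and all modelled on $M_0^n$ to order $n-4$.
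\end{theorem}

\begin{theorem}\label{t:sc}
Let $B$ be a closed homogeneous Riemannian manifold of dimension at least two, let $k\ge0$, and let $N$ be sufficiently large. Give $\Spin(N)$ a bi-invariant metric. Then every $C^\infty$-neighborhood of the product metric on $B\times\Spin(N)$ contains a homogeneous metric $g_0$ with the following property. For every $f\in C^\infty(B)$ close to zero there is a metric $g_f$, depending smoothly on $f$, which is modelled on $g_0$ to order $k$ and satisfies
\begin{equation}\label{eq:prescribed}
\|\n^{k+1}R\|^2_{g_f}=\|\n^{k+1}R\|^2_{g_0}+f .
\end{equation}
Every neighborhood of $g_0$ contains $d$-parameter families of pairwise non-isometric metrics $g_f$, for all $d$.
\end{theorem}

When $B$ is a round sphere, these manifolds are simply connected, have positive Ricci curvature and are arbitrarily close to a symmetric space.

Theorems~\ref{t:torus} and \ref{t:sc} also show that the Weyl--Schouten Theorem of \cite{N} cannot be extended to homogeneous models.

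\begin{corollary}\label{c:weyl}
For every $n\ge4$ there are a homogeneous space $M_0^n$ and a closed manifold $M^n$ which carries, for every $d$, a $d$-parameter family of pairwise conformally inequivalent metrics having the Weyl tensor of $M_0^n$ at every point. For infinitely many $n$ one can take $M^n$ simply connected.
\end{corollary}

We do not decide whether the moduli space is \emph{locally} finite-dimensional when $n=3$, nor whether the conjecture holds for simply connected four-manifolds.

\smallskip

The three constructions are independent. In Section~\ref{s:s3} we reduce Theorem~\ref{t:s3} to an elliptic system on the two-sphere whose parameters are the zeros of a polynomial. In Section~\ref{s:torus} we prove Theorem~\ref{t:torus} by solving a control problem in $\SL(n-1,\br)$. In Section~\ref{s:sc} we deduce Theorem~\ref{t:sc} from the Nash--Moser theorem. The corollaries are proved at the ends of Sections~\ref{s:s3} and \ref{s:sc}, respectively.

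All manifolds are connected and of class $C^\infty$, and $R(X,Y)=[\n_X,\n_Y]-\n_{[X,Y]}$.

\section{The Heisenberg curvature tensor on the three-sphere. Proof of Theorem~\ref{t:s3}}
\label{s:s3}

The plan is as follows. We first attach a metric of curvature $\cR_H$ to every solution of a system of two equations on a surface, involving a holomorphic function $P$ (Lemma~\ref{l:local}). When the surface is the Riemann sphere and $P$ is a polynomial of degree at most $2m$, the metric closes up on $S^3$, whatever the value of $m$ (Lemma~\ref{l:global}). We solve the system for $P=z^m$ and show that the solution persists when the zeros of $P$ are moved symmetrically (Lemma~\ref{l:ode}). The zeros can be read off from the metric, which gives the parameters.

The local theory of three-manifolds with constant principal Ricci curvatures, two of them equal, was developed in \cite{Kow}. A connection with holomorphic curves, for special values of these curvatures, has been described in lectures of R.~Bryant. We derive directly all that we need.

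\subsection{The metrics}

For a function $f$ of $z=z_1+iz_2$, put $d^cf=f_{z_2}dz_1-f_{z_1}dz_2$. Then
\[
df\wedge dz=i\,d^cf\wedge dz,\qquad dd^cf=-\Delta f\,dz_1\wedge dz_2,
\]
and $d^c\log|P|=-d\arg P$ for a nonvanishing holomorphic function $P$.

\begin{lemma}\label{l:local}
Let $P\not\equiv0$ be holomorphic on a domain $U\subset\bc$, and let $a,b$ be smooth real functions on $U$ such that
\begin{equation}\label{eq:ab}
\Delta a=-4|P|^2e^{2b},\qquad \Delta b=-4e^{2a},\qquad |P|e^b<e^a .
\end{equation}
On $U\times\br$, define
\begin{equation}\label{eq:metric}
g=\eta^2+\bigl|e^{a+it}dz+\overline P e^{b-it}d\bar z\bigr|^2,\qquad \eta=dt+\tfrac12d^c(a+b).
\end{equation}

1. The metric $g$ has curvature $\cR_H$, and $\xi=\partial_t$ is a unit eigenvector of the Ricci operator for the simple eigenvalue $2$.

2. Identify $\xi^\perp$ with $\bc$ by $dz$. Then $\n\xi$ acts on $\xi^\perp$ as multiplication by $i$. It is skew-symmetric with respect to $g$ exactly at the points where $P=0$.
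\end{lemma}

\begin{proof}
The inequality in \eqref{eq:ab} makes $g$ positive definite. By continuity it suffices to compute $R$ and $\n\xi$ where $P\ne0$. There we can replace $b$ by $b+\log|P|$ and $t$ by $t+\frac12\arg P$, and so assume that $P=1$.

Put $w=\frac12(a-b)>0$, $c=\cosh w$, $s=\sinh w$, and $\vt=\vt^1+i\vt^2=e^{(a+b)/2+it}dz$. The complex form in \eqref{eq:metric} is $e^w\vt+e^{-w}\bar\vt$, so an orthonormal coframe is
\[
\omega^1=2c\,\vt^1,\qquad\omega^2=2s\,\vt^2,\qquad\omega^3=\eta .
\]
We have $d\vt=i\eta\wedge\vt$ and $\omega^1\wedge\omega^2=(e^{2a}-e^{2b})dz_1\wedge dz_2$. Together with \eqref{eq:ab} this gives
\begin{gather*}
d\vt^1=-\eta\wedge\vt^2,\qquad d\vt^2=\eta\wedge\vt^1,\qquad d\eta=4(c^2+s^2)\,\vt^1\wedge\vt^2,\\
dd^cw=-2\,\omega^1\wedge\omega^2,\qquad dw\wedge\vt^1=-d^cw\wedge\vt^2,\qquad dw\wedge\vt^2=d^cw\wedge\vt^1 .
\end{gather*}
Hence the structure equations $d\omega^i=-\sum_j\omega^i_j\wedge\omega^j$, $\omega^i_j=-\omega^j_i$, are satisfied by
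\begin{equation}\label{eq:conn}
\omega^1_2=d^cw,\qquad\omega^1_3=-2c\,\vt^2,\qquad\omega^2_3=2s\,\vt^1 .
\end{equation}
The curvature forms are
\begin{align*}
d\omega^1_2+\omega^1_3\wedge\omega^3_2&=-2\,\omega^1\wedge\omega^2+4cs\,\vt^2\wedge\vt^1=-3\,\omega^1\wedge\omega^2,\\
d\omega^1_3+\omega^1_2\wedge\omega^2_3&=-2s\,dw\wedge\vt^2-2c\,\eta\wedge\vt^1+2s\,d^cw\wedge\vt^1=\omega^1\wedge\omega^3,\\
d\omega^2_3+\omega^2_1\wedge\omega^1_3&=2c\,dw\wedge\vt^1-2s\,\eta\wedge\vt^2+2c\,d^cw\wedge\vt^2=\omega^2\wedge\omega^3 .
\end{align*}
The curvature operator is thus diagonal, with entries $-3,1,1$. This proves assertion~1.

By \eqref{eq:conn}, $\vt^1(\n_X\xi)=-\vt^2(X)$ and $\vt^2(\n_X\xi)=\vt^1(X)$, so $dz(\n_X\xi)=i\,dz(X)$. Multiplication by $i$ is skew-symmetric precisely when the restriction of \eqref{eq:metric} to $\xi^\perp$ is a multiple of $|dz|^2$, that is, when $P=0$.
\end{proof}

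Let $S^2=\bc\cup\{\infty\}$ carry the round metric with Laplacian $\Delta_*=(1+|z|^2)^2\Delta$. For an integer $m\ge1$ and a polynomial $P$ of degree at most $2m$, put $\|P\|=|P|(1+|z|^2)^{-m}$. The function $\|P\|^2$ is smooth on $S^2$.

\begin{lemma}\label{l:global}
Suppose that $P\not\equiv0$ and that $u,v\in C^\infty(S^2)$ satisfy
\begin{equation}\label{eq:uv}
\Delta_*u=4-4\|P\|^2e^{2v},\qquad\Delta_*v=4(m+1)-4e^{2u},\qquad\|P\|e^v<e^u .
\end{equation}
Put $a=u-\log(1+|z|^2)$ and $b=v-(m+1)\log(1+|z|^2)$, and take $t$ modulo $2\pi(m+2)$. Then \eqref{eq:metric} extends to a smooth metric of curvature $\cR_H$ on $S^3$. The orbits of $\xi$ are the fibers of the Hopf fibration $S^3\to S^2$.
\end{lemma}

\begin{proof}
On $\bc$, conditions \eqref{eq:uv} are equivalent to \eqref{eq:ab}. Introduce
\begin{gather*}
\hat z=z^{-1},\qquad \hat t=t+(m+2)\arg z,\qquad \hat P=z^{-2m}P,\\
\hat a=a+2\log|z|,\qquad\hat b=b+(2m+2)\log|z| .
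\end{gather*}
The functions $\hat a,\hat b,\hat P$ are smooth at $\hat z=0$ and satisfy \eqref{eq:ab} in the variable $\hat z$. Moreover, $\eta=d\hat t+\frac12d^c(\hat a+\hat b)$ and
\[
e^{a+it}dz+\overline Pe^{b-it}d\bar z=-e^{-im\arg z}\bigl(e^{\hat a+i\hat t}d\hat z+\overline{\hat P}e^{\hat b-i\hat t}d\overline{\hat z}\bigr).
\]
So $g$ has the form \eqref{eq:metric} in both charts. As $t$ has period $2\pi(m+2)$, the transition $t\mapsto\hat t$ has degree one, and the two charts form the Hopf bundle.
\end{proof}

\subsection{The elliptic system}

For an integer $p\ge2$, let $\Gamma_p$ be the finite group of isometries of $S^2$ generated by $z\mapsto e^{2\pi i/p}z$ and $z\mapsto1/\bar z$.

\begin{lemma}\label{l:ode}
1. For every $m\ge1$, the system \eqref{eq:uv} with $P=z^m$ has a solution invariant under all the rotations $z\mapsto e^{i\theta}z$ and under $z\mapsto1/\bar z$.

2. If $p^2>2(m+1)$, the linearization in $(u,v)$ of the two equations of \eqref{eq:uv} at this solution has no nonzero $\Gamma_p$-invariant element in its kernel.
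\end{lemma}

\begin{proof}
1. Write $z=e^{x+iy}$ and look for a solution of the form
\[
u=A(x)+\log(2\cosh x),\qquad v=B(x)+(m+1)\log(2\cosh x),
\]
with $A$ and $B$ even. Away from the poles, \eqref{eq:uv} becomes
\begin{equation}\label{eq:AB}
A''=-4e^{2B},\qquad B''=-4e^{2A},\qquad B<A .
\end{equation}
The two equations have the first integral
\begin{equation}\label{eq:energy}
A'B'+2e^{2A}+2e^{2B},
\end{equation}
and they are invariant under the scaling $(A,B)(x)\mapsto(A(\lambda x)+\log\lambda,\,B(\lambda x)+\log\lambda)$.

Solve them with $A(0)=A'(0)=B'(0)=0$ and $B(0)=-\sigma\le0$. Both functions are even and strictly concave, so the right-hand sides are bounded and the solution exists for all $x$. By concavity, $e^{2A}$ and $e^{2B}$ decay exponentially, locally uniformly in $\sigma$. Therefore $A'$ and $B'$ converge exponentially, as $x\to+\infty$, to negative limits $A'_\infty$ and $B'_\infty$ depending continuously on $\sigma$. By \eqref{eq:energy},
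\[
A'_\infty B'_\infty=2+2e^{-2\sigma}\le4 .
\]
For $\sigma=0$ we have $A=B$. As $\sigma\to\infty$ we have $A\to0$ and $B'\to-4x$ on compact intervals, so $B'_\infty\to-\infty$, and hence $B'_\infty/A'_\infty\to\infty$. Thus $B'_\infty/A'_\infty=m+1$ for some $\sigma>0$. For this $\sigma$ the inequality $B<A$ holds everywhere, since $(A-B)''=4(e^{2A}-e^{2B})$.

After scaling, $A'_\infty=-1$ and $B'_\infty=-(m+1)$. Then $u$ and $v$ are bounded and have bounded Laplacians on the twice punctured sphere. The singularities are therefore removable, and $u,v$ are smooth by elliptic regularity. The inequality in \eqref{eq:uv} holds at the poles because $\|P\|$ vanishes there.

2. An element $(\alpha,\beta)$ of the kernel satisfies
\[
\alpha_{xx}+\alpha_{yy}=-8e^{2B}\beta,\qquad\beta_{xx}+\beta_{yy}=-8e^{2A}\alpha .
\]
Let $(\alpha_l(x),\beta_l(x))$ be its coefficient of $\cos ly$ or of $\sin ly$. If $(\alpha,\beta)$ is $\Gamma_p$-invariant, these coefficients are even in $x$, and they vanish unless $p$ divides $l$.

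Let $l\ge p$. Then $\alpha_l,\beta_l\to0$ as $x\to\pm\infty$, and the maximum principle gives
\[
l^2\max|\alpha_l|\le8e^{2B(0)}\max|\beta_l|,\qquad l^2\max|\beta_l|\le8e^{2A(0)}\max|\alpha_l| .
\]
If $(\alpha_l,\beta_l)\neq0$, it follows from this and \eqref{eq:energy} that
\[
l^2\le8e^{A(0)+B(0)}\le4(e^{2A(0)}+e^{2B(0)})=2(m+1),
\]
contrary to the assumption on $p$.

For $l=0$, the even solutions of $\alpha''=-8e^{2B}\beta$, $\beta''=-8e^{2A}\alpha$ form a two-dimensional space. Scaling produces the solution $Y_1=(1+xA',1+xB')$, both components of which tend to $-\infty$ as $x\to+\infty$. Let $Y_2$ be the even solution with $\alpha(0)=0$, $\beta(0)=1$. As long as $\beta>0$, the function $\alpha$ is strictly concave and nonpositive, so $\beta$ is convex and $\beta\ge1$. This therefore persists for all $x$, and for $Y_2$ we have $\alpha\to-\infty$ and $\beta\to+\infty$. Consider a nontrivial combination $c_1Y_1+c_2Y_2$. Its first component can be bounded only if $c_1c_2<0$, and its second only if $c_1c_2>0$. Hence $(\alpha_0,\beta_0)=0$.
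\end{proof}

\subsection{Proof of Theorem~\ref{t:s3} and Corollary~\ref{c:all}}

Given $d\ge1$, put $p=4d+1$ and $m=dp$. Then $p^2=4m+p>2(m+1)$. For $\ve\in\br^d$, let
\[
P_\ve(z)=\prod\nolimits_{j=1}^d(z^p-\ve_j)(1-\ve_jz^p).
\]
Then $P_0=z^m$, $\deg P_\ve\le2m$, and $\|P_\ve\|^2$ is $\Gamma_p$-invariant.

Regard the two equations of \eqref{eq:uv} as a smooth map from pairs of $\Gamma_p$-invariant functions of class $C^{2,1/2}$ to pairs of $\Gamma_p$-invariant functions of class $C^{0,1/2}$, depending smoothly on $\ve$. At $\ve=0$ and the solution of Lemma~\ref{l:ode}, its derivative in $(u,v)$ is a compact perturbation of the isomorphism $\Delta_*-1$. It is injective by assertion~2 of that lemma, hence is an isomorphism. The implicit function theorem and elliptic regularity give smooth solutions $(u_\ve,v_\ve)$ depending smoothly on small $\ve$. The inequality in \eqref{eq:uv} is an open condition. By Lemma~\ref{l:global} we obtain a smooth family of metrics $g_\ve$ of curvature $\cR_H$ on $S^3$.

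Restrict to the open set $0<\ve_1<\dots<\ve_d$, and suppose that $g_\ve$ and $g_{\ve'}$ are isometric. By Lemma~\ref{l:local}, an isometry takes $\xi$ to $\pm\xi$, and it induces a conformal or anticonformal transformation $\tau$ of the orbit space $S^2$ taking the zeros of $P_\ve$ to the zeros of $P_{\ve'}$.

Each of the $2d$ concentric circles $|z|=\ve_j^{\pm1/p}$ contains $p$ zeros of $P_\ve$, whereas any other circle of $S^2$ contains at most $4d<p$ of them. So $\tau$ takes these concentric circles to the corresponding circles for $\ve'$. It must then preserve $\{0,\infty\}$, the only pair of points symmetric with respect to all of them. Hence $\tau$ acts on $\log|z|$ by an isometry of the line. This isometry takes $\{\pm\frac1p\log\ve_j\}$ to $\{\pm\frac1p\log\ve'_j\}$. Both sets are centered at $0$, so they coincide and $\ve=\ve'$. This proves Theorem~\ref{t:s3}.

For Corollary~\ref{c:all} with $n\ge4$, take the products of the metrics $g_\ve$ with a fixed round sphere $S^{n-3}$. They all have the same curvature. Every metric on $S^3$ is de Rham irreducible, so the products are pairwise non-isometric by the uniqueness of the de Rham decomposition of the universal cover. \qed

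\section{Torus bundles. Proof of Theorem~\ref{t:torus}}
\label{s:torus}

We start with metrics on $\br^n$ which contain an arbitrary function of one variable. Deformations of solvable groups of this general kind appear in \cite{KTV2}, and the homogeneous members of the family are close to the examples of \cite{Meu}. The work lies in choosing the model so that the deformations descend to closed manifolds.

\subsection{The metrics}

In this section $m=n-1\ge3$, and $e_1,\dots,e_m$ is the standard basis of $\br^m$. Put
\[
S=\id-m\,e_1e_1^t,\qquad E_{ij}=e_je_i^t-e_ie_j^t,\qquad E=E_{m-1,m}.
\]
Note that $\operatorname{Tr}S=0$.

\begin{lemma}\label{l:omega}
1. There exist $\kappa_1,\dots,\kappa_{m-1}>0$ such that the matrix $\Omega=S-\sum_{i=1}^{m-1}\kappa_iE_{i,i+1}$ satisfies $e^\Omega=\id$.

2. The matrices $E(s)=e^{-s\Omega}Ee^{s\Omega}$, $s\in\br$, generate the Lie algebra $\mathfrak{sl}(m,\br)$.
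\end{lemma}

\begin{proof}
1. Take a real $m\times m$ matrix $\Omega$ whose eigenvalues are simple and lie in $2\pi i\bz$. Then $e^\Omega=\id$, $\operatorname{Tr}\Omega=0$, and $\Omega$ has a cyclic vector $z$. The matrix
\[
G=\int_0^\infty e^{-2s}(e^{s\Omega}z)(e^{s\Omega}z)^t\,ds
\]
is positive definite and satisfies $\Omega G+G\Omega^t=2G-zz^t$. Change the basis so that $G=\id$ and $z$ is a multiple of $e_1$. The symmetric part of $\Omega$ is then $\id-\frac12zz^t$. As its trace is zero, it equals $S$. Write $\Omega=S-K$ with $K$ skew-symmetric.

A $K$-invariant subspace containing $e_1$ is $\Omega$-invariant, so $e_1$ is cyclic for $K$. In the orthonormal basis obtained from $e_1,Ke_1,K^2e_1,\dots$ by the Gram--Schmidt process, $K$ has the required tridiagonal form, and $S$ is unchanged.

2. The $E(s)$ generate a nonzero ideal of the Lie algebra $\mathfrak g$ generated by $\Omega$ and $E$. It therefore suffices to show that $\mathfrak g=\mathfrak{sl}(m,\br)$. Let $\mathfrak{so}_j$ be the algebra of skew-symmetric operators on the span of $e_j,\dots,e_m$. We have $\mathfrak{so}_{m-1}\subset\mathfrak g$. If $\mathfrak{so}_j\subset\mathfrak g$ and $2\le j\le m-1$, then $\mathfrak g$ contains $S-\sum_{i<j}\kappa_iE_{i,i+1}$. The bracket of this matrix with $E_{jm}$ is $\pm\kappa_{j-1}E_{j-1,m}$, so $\mathfrak{so}_{j-1}\subset\mathfrak g$. Hence $\mathfrak g$ contains $\mathfrak{so}(m)$, and therefore also $S$. As $\mathfrak{so}(m)$ acts irreducibly on traceless symmetric matrices, $\mathfrak g=\mathfrak{sl}(m,\br)$.
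\end{proof}

Fix such an $\Omega$. For a smooth function $u:\br\to\br$, define $\Phi:\br\to\SL(m,\br)$ and a metric $g_u$ on $\br\times\br^m$ by
\begin{equation}\label{eq:gu}
\Phi'=(\Omega+u(t)E)\Phi,\qquad\Phi(0)=\id,\qquad g_u=dt^2+\|\Phi(t)\,dx\|^2 .
\end{equation}
For $u=0$ this is a left-invariant metric on a semidirect product $\br\ltimes\br^m$. We take it as the model $M_0^n$.

\begin{lemma}\label{l:frenet}
Every metric $g_u$ is modelled on $M_0^n$ to order $n-4$. Moreover, $\|\n^{n-3}R\|^2=Q(u(t))$, where $Q$ is a polynomial of degree two which does not depend on $u$.
\end{lemma}

\begin{proof}
Let $X_1,\dots,X_m$ be the orthonormal frame of the slices $t=\mathrm{const}$ dual to $\Phi\,dx$, and regard $S$ as an operator on the slices by means of this frame. The $X_i$ commute, and the matrix of $X\mapsto[\partial_t,X]$ in this frame is $-(\Omega+uE)$. The Koszul formula gives $\n_t\partial_t=0$ and
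\[
\n_{X_i}\partial_t=SX_i,\qquad\n_{X_i}X_j=-S_{ij}\partial_t,\qquad\n_tX_i=k_iX_{i+1}-k_{i-1}X_{i-1},
\]
where $k_0=k_m=0$, $k_i=\kappa_i$ for $1\le i\le m-2$, and $k_{m-1}=\kappa_{m-1}-u$. For $X,Y,Z$ tangent to a slice we obtain
\begin{equation}\label{eq:Rgu}
\begin{gathered}
R(X,Y)Z=\<SX,Z\>SY-\<SY,Z\>SX,\\
R(X,Y)\partial_t=0,\qquad R(X,\partial_t)\partial_t=-(\n_tS+S^2)X .
\end{gathered}
\end{equation}
If the components of a tensor depend only on $t$, its derivatives in the directions $X_i$ are obtained from it algebraically, using only $S$. By induction, the components of $\n^jR$ are universal polynomials in those of $S,\n_tS,\dots,\n_t^{j+1}S$, and $\n_t^{j+1}S$ enters linearly with constant coefficients.

Now $S=\id-mX_1\otimes X_1$. For $l\le m-2$, the components of $\n_t^lX_1$ are constants independent of $u$. Those of $\n_t^{m-1}X_1$ differ from such constants by the term $-\kappa_1\cdots\kappa_{m-2}\,u\,X_m$. Hence for $j\le m-3=n-4$ the components of $\n^jR$ are the same as for $M_0^n$, while $\n^{n-3}R=T_0+uT_1$, where $T_0$ and $T_1$ have constant components. By the last formula of \eqref{eq:Rgu}, $T_1\ne0$.
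\end{proof}

\subsection{Closing up}

For an $L$-periodic function $u$, let $\mu(u)=\Phi(L)$. Suppose that $\mu(u)=A\in\SL(m,\bz)$. Then $\Phi(t+L)=\Phi(t)A$, so $g_u$ is invariant under the integer translations in $x$ and under $(t,x)\mapsto(t+L,A^{-1}x)$. It descends to a metric of volume $L$ on $M_A$.

\begin{lemma}\label{l:control}
For every $A\in\SL(m,\br)$ there exist $L\in\mathbb N$ and a nonconstant $L$-periodic trigonometric polynomial $u_*$ such that $\mu(u_*)=A$ and the differential of $\mu$ at $u_*$, restricted to trigonometric polynomials, is surjective.
\end{lemma}

\begin{proof}
We use a standard fact (see \cite{JS}). If a set of vectors generates the Lie algebra of a connected Lie group, then every element of the group is a finite product of elements of the corresponding one-parameter subgroups, and some such product, viewed as a function of the times, is a submersion at some point. Concatenating two products and using Lemma~\ref{l:omega}, we find $s_1,\dots,s_r$ such that the map
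\[
F(\tau)=\exp(\tau_rE(s_r))\cdots\exp(\tau_1E(s_1)),\qquad\tau\in\br^r,
\]
takes the value $A$ at a point $\tau^0$ where it is a submersion. As $E(s)$ has period $1$, we can assume that $2j-1\le s_j<2j$. Put $L=2r+1$.

The matrix $\Psi=e^{-t\Omega}\Phi$ satisfies $\Psi'=u(t)E(t)\Psi$ and $\Psi(L)=\mu(u)$. Let $\delta_j\ge0$ be a bump function of integral one supported near $s_j$. As the supports shrink, the map $\tau\mapsto\mu(\sum_j\tau_j\delta_j)$ converges to $F$ in $C^1$ on compact sets. It remains $C^1$-close to $F$ when the $\delta_j$ are replaced by sufficiently good uniform approximations by trigonometric polynomials. It then takes the value $A$ at a point near $\tau^0$ where it is a submersion.

Near the resulting function, in a sufficiently large finite-dimensional space of trigonometric polynomials, $\mu^{-1}(A)$ is a manifold of dimension at least two consisting of regular points of $\mu$. So it contains a nonconstant $u_*$.
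\end{proof}

\subsection{Proof of Theorem~\ref{t:torus}}

Let $A\in\SL(m,\bz)$ and take $L$ and $u_*$ from Lemma~\ref{l:control}. By Lemma~\ref{l:frenet}, for $u\in\mu^{-1}(A)$ the numbers
\[
I_j(u)=\int_0^LQ(u(t))^j\,dt=\int_{M_A}\|\n^{n-3}R\|^{2j},\qquad j\ge1,
\]
are isometry invariants of $g_u$. The differential of $I_j$ at $u_*$ is integration against $(Q^j)'(u_*)$. The polynomials $(Q^j)'$ have distinct degrees and $u_*$ takes an interval of values, so these differentials are linearly independent, already on trigonometric polynomials.

Given $d$, choose a finite-dimensional space $V\ni u_*$ of trigonometric polynomials on which, at $u_*$, the differential $d\mu$ is surjective and $dI_1,\dots,dI_{d+m^2-1}$ are independent. Near $u_*$, the set $V\cap\mu^{-1}(A)$ is a submanifold of codimension $m^2-1$ in $V$. Hence some $d$ of the functions $I_j$ have independent differentials on it. They are coordinates on a $d$-dimensional submanifold through $u_*$, and the corresponding metrics are pairwise non-isometric. These metrics are real analytic, have volume $L$, and are modelled on $M_0^n$ to order $n-4$. \qed

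\section{Simply connected examples. Proof of Theorem~\ref{t:sc} and Corollary~\ref{c:weyl}}
\label{s:sc}

Here we pull back the bundle $\SO(N+1)\to S^N$ by a map $\phi:B\to S^N$. The first $k$ derivatives of the curvature of the total space depend on $\phi$ only through the inner products of its derivatives of order at most $k+2$. The number of these inner products does not grow with $N$, so prescribing them is an underdetermined problem. We solve it by the method of Nash \cite{Nash}; immersions with prescribed higher-order data are treated in the same spirit in \cite[Section~3.1]{Gro}.

Throughout the section $r=k+2$, and $S^N$ is the unit sphere of $\br^{N+1}$, with the standard basis $e_0,\dots,e_N$.

\subsection{Maps with prescribed inner products of derivatives}

Call $\phi:B\to\br^{N+1}$ \emph{free} if at every point its partial derivatives of orders $0,1,\dots,2r+2$ are linearly independent. This is an open condition, independent of the coordinates.

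Finite sums of eigenfunctions of the Laplacian are dense in $C^\infty(B)$. Hence a finite sum of eigenspaces, including the constants, realizes all $(2r+2)$-jets at one point, and by homogeneity at every point. Let $\chi_1,\dots,\chi_N$ be an $L^2$-orthonormal basis of the orthogonal complement of the constants in this sum. The function $\sum\chi_i^2$ is invariant under isometries, so after a common rescaling it equals $1$. For $0<\ve<1$, the map
\[
\phi_0=\bigl(\sqrt{1-\ve^2},\ve\chi_1,\dots,\ve\chi_N\bigr):B\to S^N
\]
is free, and it is equivariant with respect to an orthogonal representation of the isometry group of $B$. It tends to the constant map $e_0$ as $\ve\to0$. Appending zeros, we obtain such maps for all larger $N$.

Let $D$ be the geodesic vector field on $TB$. For a function $\phi$ on $B$ we have $D^j\phi(v)=\frac{d^j}{dt^j}\big|_{t=0}\phi(\exp tv)$, a homogeneous polynomial of degree $j$ in $v$. Put
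\[
q_j(\phi)=\|D^j\phi\|^2\in C^\infty(S^{2j}T^*B).
\]

\begin{lemma}\label{l:nash}
1. For every $f\in C^\infty(B)$ close to zero there is a map $\phi_f:B\to S^N$, depending smoothly on $f$ and equal to $\phi_0$ for $f=0$, such that
\begin{equation}\label{eq:q}
q_j(\phi_f)=q_j(\phi_0)\quad(0\le j\le r),\qquad q_{r+1}(\phi_f)=q_{r+1}(\phi_0)+f\|v\|^{2r+2}.
\end{equation}

2. In any local coordinates, the difference
\[
\<\partial^\alpha\phi_f,\partial^\beta\phi_f\>-\<\partial^\alpha\phi_0,\partial^\beta\phi_0\>
\]
vanishes for $|\alpha|+|\beta|\le2r+1$. For $|\alpha|=|\beta|=r+1$, it is the corresponding component of the totally symmetric tensor with polynomial $f\|v\|^{2r+2}$.
\end{lemma}

\begin{proof}
1. We use the Nash--Moser theorem in the following form \cite[Theorem~III.1.1.3]{Ham}. If the derivative of a smooth tame map between tame Fr\'echet spaces has a smooth tame family of right inverses on a neighborhood of a point, then the map has a smooth local right inverse through that point. Spaces of smooth sections over a closed manifold are tame, and nonlinear differential operators are smooth tame maps.

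Apply this to $q=(q_0,\dots,q_{r+1})$ on the open set of free maps $B\to\br^{N+1}$. For a variation $\psi$ of $\phi$, put $u_i=\<\psi,D^i\phi\>$. By the Leibniz rule,
\begin{equation}\label{eq:dq}
dq_j(\psi)=2\<D^j\psi,D^j\phi\>=2\sum\nolimits_{l=0}^j(-1)^l\tbinom jl D^{j-l}u_{j+l}.
\end{equation}
To solve $dq_j(\psi)=h_j$ for $0\le j\le r+1$, set $u_i=0$ for odd $i$ and find $u_0,u_2,\dots,u_{2r+2}$ successively from \eqref{eq:dq}. Since $\phi$ is free, at each point there is a unique vector $\psi$ in the span of its derivatives of order at most $2r+2$ which has these inner products $u_i$. The resulting right inverse is a differential operator in $(\phi,h)$, so the theorem applies. The equation for $q_0$ says that $\phi_f$ takes values in $S^N$.

2. Let $K(x,y)=\<\phi_f(x),\phi_f(y)\>-\<\phi_0(x),\phi_0(y)\>$. The differences in question are the values of $\partial_x^\alpha\partial_y^\beta K$ on the diagonal. Suppose that all the derivatives of $K$ of order less than $l$ vanish on the diagonal. Then $K(x,y)=\sigma_x(y-x)+O(\|y-x\|^{l+1})$, where $\sigma_x$ is a homogeneous polynomial of degree $l$. If $l$ is odd, then $\sigma=0$, because $K$ is symmetric. If $l=2j$, differentiating $j$ times in each variable along a geodesic gives
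\[
q_j(\phi_f)-q_j(\phi_0)=(-1)^j(2j)!\,\sigma .
\]
The assertion now follows from \eqref{eq:q} by induction on $l$.
\end{proof}

\subsection{The metrics}

Give $\SO(N+1)$ the bi-invariant metric which induces the chosen one on the stabilizer $\SO(N)$ of $e_0$. For $\phi:B\to S^N$, consider the submanifold
\[
M_\phi=\{(x,A)\in B\times\SO(N+1)\,:\,Ae_0=\phi(x)\}
\]
with the induced metric. Let $h$ be an isometry of $B$, and let $a\in\Or(N+1)$ and $b\in\Or(N)$ satisfy $\det a=\det b$. Then
\begin{equation}\label{eq:move}
(x,A)\mapsto(hx,aAb)
\end{equation}
is an isometry of the ambient space taking $M_\phi$ to $M_{a\phi h^{-1}}$. In particular, $M_{\phi_0}$ is homogeneous.

\begin{lemma}\label{l:curv}
The manifold $M_{\phi_f}$ is modelled on $M_{\phi_0}$ to order $k$. At its point $(x,A)$ we have $\|\n^{k+1}R\|^2=C+cf(x)$, where $C$ and $c>0$ are constants independent of $f$.
\end{lemma}

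\begin{proof}
Fix $x_0\in B$ and coordinates near it. For this proof, rotate $\phi_0$ so that $\phi_0(x_0)=e_0$. Let $W\subset\br^{N+1}$ be the span of the derivatives of $\phi_0$ at $x_0$ of orders $0,\dots,r$. Freeness implies that $W^\perp\neq0$.

Take a point $(x,A)\in M_{\phi_f}$ and an isometry $h$ with $hx=x_0$. By equivariance and Lemma~\ref{l:nash}, the derivatives of order at most $r$ of $\phi_fh^{-1}$ and of $\phi_0$ at $x_0$ have the same Gram matrix. So for some $a\in\Or(N+1)$, the map $\phi=a\phi_fh^{-1}$ has the same $r$-jet at $x_0$ as $\phi_0$. With $b=(aA)^{-1}$, the isometry \eqref{eq:move} takes $(x,A)$ to the point $o=(x_0,\id)$ of $M_\phi$. The submanifolds $M_\phi$ and $M_{\phi_0}$ have contact of order $r=k+2$ at $o$. Their second fundamental forms $\II$ therefore agree at $o$ together with $k$ covariant derivatives. By the Gauss equation, so do their curvature tensors. This proves the first statement.

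By Lemma~\ref{l:nash} again, the derivatives of order $r+1$ of $\phi$ and $\phi_0$ at $x_0$ have the same $W$-components. Denote their $W^\perp$-components by $\nu,\nu^0\in S^{r+1}T_{x_0}^*B\otimes W^\perp$, and let $\nu_i,\nu_i^0$ be the coordinates of these in an orthonormal basis of $W^\perp$. For a suitable multiple $d\lambda$ of the volume of the unit sphere in $T^*_{x_0}B$ we have $\|v\|^{2r+2}=\int\lambda(v)^{2r+2}d\lambda$. Hence the last statement of Lemma~\ref{l:nash} reads
\begin{equation}\label{eq:gram}
\sum\nolimits_i\nu_i\otimes\nu_i-\sum\nolimits_i\nu^0_i\otimes\nu^0_i=f(x)\int\lambda^{r+1}\otimes\lambda^{r+1}\,d\lambda .
\end{equation}

For $y\perp e_0$, write $\hat y=ye_0^t-e_0y^t\in\mathfrak{so}(N+1)$. The space $T_oM_\phi$ is spanned by $\mathfrak{so}(N)$ and the vectors $\tilde X=(X,\widehat{d\phi X})$, $X\in T_{x_0}B$. For $y\in W^\perp$, the vector $\hat y$ is normal to it. Changing $\nu$ changes $\n^{k+1}\II$ at $o$ by the corresponding increment of $\hat\nu$, evaluated on the projections of the arguments to $T_{x_0}B$, and leaves the lower derivatives of $\II$ unchanged. Differentiating the Gauss equation $k+1$ times, we obtain
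\[
\n^{k+1}R=T+\mathcal L(\nu)\quad\text{at }o,
\]
with $T$ fixed and $\mathcal L$ linear. Conjugation by $\Or(W^\perp)$ is of the form \eqref{eq:move}. It fixes $o$, the $r$-jet and the $W$-components, and it rotates $\nu$. Thus $\|T+\mathcal L(\nu)\|^2$ is an $\Or(W^\perp)$-invariant polynomial in $\nu$ of degree at most two, and so
\[
\|\n^{k+1}R\|^2=\|T\|^2+\|\mathcal L(\nu)\|^2=\|T\|^2+\sum\nolimits_i\mathcal Q(\nu_i)
\]
for a positive semidefinite quadratic form $\mathcal Q$ on $S^{r+1}T_{x_0}^*B$. By \eqref{eq:gram}, this equals $C+cf(x)$, where $C$ is the value for $M_{\phi_0}$ and $c=\int\mathcal Q(\lambda^{r+1})\,d\lambda$. The powers $\lambda^{r+1}$ span $S^{r+1}T_{x_0}^*B$, so $c>0$ unless $\mathcal L=0$.

It remains to see that $\mathcal L\ne0$. Since $\phi_0$ is an immersion and $\dim B\ge2$, we can choose $X,Y\in T_{x_0}B$ with $d\phi X$ and $d\phi Y$ orthonormal. Take a unit vector $y\in W^\perp$ and put
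\[
V=y(d\phi X)^t-(d\phi X)y^t\in\mathfrak{so}(N).
\]
The left-invariant field defined by $V$ is tangent to $M_\phi$. Hence $\II(\tilde Z,V)$ is the normal component of $\frac12[\widehat{d\phi Z},V]=-\frac12\widehat{Vd\phi Z}$, for every $Z\in T_{x_0}B$. In particular, $\II(\tilde X,V)=-\frac12\hat y$ and $\II(\tilde Y,V)=0$. By the Gauss equation, the part of $\<(\n^{k+1}_{\tilde Y,\dots,\tilde Y}R)(\tilde X,\tilde Y)\tilde Y,V\>$ which is linear in $\nu$ is a nonzero multiple of $\<\nu(Y,\dots,Y),y\>$. So $\mathcal L\ne0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:sc} and Corollary~\ref{c:weyl}}

Let $s$ be a local section of $\SO(N+1)\to S^N$ with $s(e_0)=\id$. For $\phi$ close to the constant map $e_0$, the map $(x,b)\mapsto(x,s(\phi(x))b)$ identifies $B\times\SO(N)$ with $M_\phi$. The resulting metric depends smoothly on $\phi$ and is the product metric when $\phi=e_0$. Take $\ve$ small in the definition of $\phi_0$, and let $g_f$ be the lift to $B\times\Spin(N)$ of the metric obtained from $\phi_{f/c}$. Then $g_0$ is homogeneous and is as close to the product metric as we wish. By Lemma~\ref{l:curv}, $g_f$ is modelled on $g_0$ to order $k$ and satisfies \eqref{eq:prescribed}.

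The projection to $B$ is a Riemannian submersion with mutually isometric fibers, provided we add to the metric of $B$ a constant multiple of $q_1(\phi_0)$. This metric on $B$ does not depend on $f$. By \eqref{eq:prescribed}, the integrals $\int_Bf^i$, $i\ge1$, taken with respect to it are therefore isometry invariants of $g_f$.

Choose a small nonconstant function $f_*$ and put $f_\tau=f_*+\sum_{j=1}^d\tau_jf_*^{j-1}$. At $\tau=0$, the Jacobian matrix of $\tau\mapsto(\int_Bf_\tau^i)_{i=1}^d$ has entries $i\int_Bf_*^{i-1}f_*^{j-1}$. It is nonsingular, since $1,f_*,\dots,f_*^{d-1}$ are linearly independent. So the metrics $g_{f_\tau}$ are pairwise non-isometric for small $\tau$. This proves Theorem~\ref{t:sc}.

We turn to Corollary~\ref{c:weyl}. Multiplying a metric by a positive function divides the norm of its Weyl tensor by that function. Hence a conformal diffeomorphism between two manifolds with the same curvature $\cR$ is an isometry, provided that the Weyl part of $\cR$ is nonzero. It suffices to check this condition for our models.

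If the Weyl tensor vanishes, the sectional curvatures of any four orthonormal vectors satisfy $K_{01}+K_{23}=K_{03}+K_{12}$. For the vectors $\partial_t,X_1,X_2,X_3$ of the model of Theorem~\ref{t:torus}, formula \eqref{eq:Rgu} gives $-(n-2)^2-1$ on the left and $n-3$ on the right. So its Weyl tensor is nonzero, which proves the first statement of the corollary. For the second, take $B$ to be a sphere in Theorem~\ref{t:sc}. The product $B\times\Spin(N)$ is not conformally flat for large $N$, so neither is a sufficiently close metric $g_0$. \qed

\end{document}
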